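# Local Polynomial Inference for Optimal Transport Maps on Unknown Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper constructs an estimator of the optimal transport map between two distributions on $\mathbb R^d$, $d\ge2$, that is asymptotically normal at every point of the source's support, boundary points included. The supports are unknown and need not be convex, and the source density need only be Hölder continuous. Pointwise limit theory for smooth multivariate transport maps was previously confined, to our knowledge, to the flat torus. The estimator is a local polynomial regression of a nearly unbiased analogue of the empirical distribution function. We give consistent standard errors and determine the minimax rates in pointwise and uniform loss, including logarithmic factors. As an application, we obtain confidence bands that cover the map on the whole support.

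## 1 Introduction

Optimal transport maps are widely used to compare distributions in statistics, economics and the sciences. They also define multivariate ranks and quantiles (Chernozhukov, Galichon, Hallin and Henry, 2017). Their estimation in integrated loss is well understood: Hütter and Rigollet (2021) showed that an $\alpha$-smooth map has minimax rate $n^{-\alpha/(2\alpha+d-2)}$, up to logarithms. See Manole, Balakrishnan, Niles-Weed and Wasserman (2024) and Divol, Niles-Weed and Pooladian (2025) for later developments, and Balakrishnan, Manole and Wasserman (2025) for a review.

Much less is known about the value of the map at a point. The closest result to ours is the central limit theorem of Manole, Balakrishnan, Niles-Weed and Wasserman (2023) for the transport map between kernel density estimates. It holds on the flat torus, for $d\ge3$ and densities of smoothness greater than two. Goldman and Huesmann (2022) obtain Gaussian fluctuations for the uniform matching problem on tori of dimension two and three. Ponnoprat, Okano and Imaizumi (2024) give confidence bands on the line. To our knowledge, pointwise inference on Euclidean domains with a boundary has remained open for $d\ge2$, as has the construction of confidence bands.

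A boundary is an obstacle even at interior points, because the map depends on both distributions globally. An error in a density estimate near the boundary therefore spreads to the whole domain. Boundary-corrected multivariate density estimators usually take the domain as known (Bertin, Klutchnikoff and Ouimet, 2023; Bertin and Klutchnikoff, 2026).

We solve this problem with an idea of Cattaneo, Jansson and Ma (2020). They estimate a univariate density without knowing its support by evaluating the empirical distribution function at the observations and fitting a local polynomial to those values. No preliminary density estimate is formed, and the design points account for the boundary. A distribution function is the transport map to the uniform law, so the same plan makes sense for transport maps once the empirical distribution function has a counterpart. We construct one, with negligible bias up to the boundary.

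For the resulting estimator, in every dimension $d\ge2$ and for every smoothness $\alpha>1$, we establish (i) a Gaussian approximation at interior and boundary points, valid at the rate-optimal bandwidth, (ii) consistency of a simple variance estimator, and (iii) the exact minimax rates in pointwise and uniform loss. We then apply these results to construct confidence bands.

Several other ingredients are borrowed. Linearizing the transport problem to an elliptic equation underlies Manole et al. (2023), and González-Sanz and Sheng (2024) study this linearization on domains with boundary. Correcting a pilot estimator with weights that satisfy a balance constraint follows Javanmard and Montanari (2014) and Hirshberg and Wager (2021). Our pilot is a multiscale fit in the spirit of Nemirovski (2000). The lower bounds adapt the perturbations of Hütter and Rigollet (2021).

Section 2 defines the estimator, and Section 3 states its properties. Section 4 treats confidence bands, and Section 5 concludes. All proofs are in the supplemental appendix (SA) that follows the references.

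## 2 Boundary Adaptive Transport Map Estimation

We observe independent random samples $X_1,\dots,X_{2n}$ from $P$ and $Y_1,\dots,Y_{2n}$ from $Q$. The target is the map $T$ that pushes $P$ to $Q$ and is the gradient of a convex function (Brenier, 1991). Let $\mathcal D$ denote the first $n$ observations of both samples, and let $P_n$ and $Q_n$ be their empirical measures. We write $P[g(S)]=\int g(S(x))\,dP(x)$, and $D$ denotes the Jacobian.

Fix $\alpha>1$ and $M\ge2$, and put $m=\lceil\alpha\rceil-1$. Let $[V]_\alpha$ be the Hölder constant of order $\alpha-m$ of $D^mV$ on $\mathbb R^d$. Let $\mathcal T$ be the set of gradient maps $S:\mathbb R^d\to\mathbb R^d$ with

$$M^{-1}I\preceq DS\preceq MI,\qquad |S(0)|\le M,\qquad [S]_\alpha\le M .$$

Let $\delta$ be the largest power of two not exceeding $(\log n/n)^{1/d}$, and set

$$b=n^{-1/d}e^{\sqrt{\log n}},\qquad \eta=(\log n)^{-4}.$$

The construction starts from a pilot map. Let $\{\psi_{jk}\}$, $j\ge0$, be an orthonormal basis of compactly supported Daubechies wavelets on $\mathbb R^d$ of class $C^d$, with the scaling functions included at level $0$. Define

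$$\tilde T\in\operatorname*{argmin}_{S\in\mathcal T}\ \max_{2^{-j}\ge\delta}\ \max_k\big|P_n[\psi_{jk}(S)]-Q_n[\psi_{jk}]\big| .$$

This criterion compares two empirical measures directly, so the basis needs no boundary correction.

Next we correct the pilot at each observation. For $g:\mathbb R^d\to\mathbb R^d$, a center $y_0$ and a scale $\beta$, put $\rho(y)=\beta+|y-y_0|$. Let $\|g\|_{y_0,\beta}$ be the smallest $L$ such that, whenever $|y'-y|\le\rho(y)/2$,

$$|g(y)|\le L\rho(y)^{1-d},\qquad |Dg(y)|\le L\rho(y)^{-d},\qquad |Dg(y')-Dg(y)|\le L|y'-y|^\gamma\rho(y)^{-d-\gamma}.$$

Here $\gamma\in(0,1)$ is a fixed exponent with $\gamma\le\alpha-1$. For $i\le n$, let $\hat g_i$ minimize $\|g\|_{\tilde T(X_i),b}$ subject to

$$\Big|\nabla v(X_i)-P_n\big[Dg(\tilde T)\nabla v\big]\Big|\le\eta\max_{l\le n}|\nabla v(X_l)|+\eta^{-1}b^\alpha[\nabla v]_\alpha \tag{1}$$

for all $v$ with $[\nabla v]_\alpha<\infty$. Our counterpart of the empirical distribution function is

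$$\hat F(X_i)=\tilde T(X_i)+\frac1n\sum_{l=n+1}^{2n}\Big\{\hat g_i(Y_l)-\hat g_i(\tilde T(X_l))\Big\}.$$

To see the analogy, take $d=1$ and $Q$ uniform on $[0,1]$. The function $g(y)=\mathbb 1\{y>\tilde T(X_i)\}$ then plays the role of $\hat g_i$. If the average over the $Y_l$ is replaced by its expectation, a pilot with values in $[0,1]$ cancels, and what remains is the empirical distribution function at $X_i$. For $d\ge2$, the step function is replaced by the gradient of a Neumann Green's function. Constraint (1) finds a substitute for this gradient without estimating the domain or the density.

The estimator is the intercept of a local polynomial fit to these values:

$$\hat T(x)=\hat{\boldsymbol\beta}(x)'\mathbf e_0,\qquad \hat{\boldsymbol\beta}(x)=\operatorname*{argmin}_{\boldsymbol\beta}\sum_{i=1}^n\Big|\hat F(X_i)-\boldsymbol\beta'\mathbf r_p(t_i)\Big|^2K(t_i),\qquad t_i=\frac{X_i-x}h .$$

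Here $\mathbf r_p$ lists the monomials of degree at most $p$, $\mathbf e_0$ selects the constant, $K$ is a kernel and $h$ is a bandwidth. Equivalently, $\hat T(x)=\sum_{i\le n}w_i\hat F(X_i)$, where

$$w_i=\frac{\hat k(t_i)}{nh^d},\qquad \hat k(t)=\mathbf e_0'\hat{\mathbf A}^{-1}\mathbf r_p(t)K(t),\qquad \hat{\mathbf A}=\frac1{nh^d}\sum_{i=1}^n\mathbf r_p(t_i)\mathbf r_p(t_i)'K(t_i).$$

The bandwidth enters only in this last step.

By the Arzelà–Ascoli theorem, $\tilde T$ exists, and so does $\hat g_i$ whenever (1) is feasible. Any measurable choices may be used. If (1) is infeasible or $\hat{\mathbf A}$ is singular, we set $\hat T(x)=0$.

## 3 Main Technical Results

We give a distributional approximation, a variance estimator and the minimax rates. They rest on two assumptions.

**Assumption 1 (DGP).** *The law $P$ has a density $f$ on a connected open set $\Omega\subset B(0,M)$, with $M^{-1}\le f\le M$ and $\gamma$-Hölder constant at most $M$. In the ball of radius $1/M$ around each boundary point, $\Omega$ is the region above a graph over the tangent plane, and the gradient of the graph function has $\gamma$-Hölder constant at most $M$. The law $Q$ is the image of $P$ under some $T\in\mathcal T$.*

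We write $\mathcal X$ for the closure of $\Omega$. As in Hütter and Rigollet (2021), smoothness is imposed on the map. The exponent $\gamma$ may be arbitrarily small, however large $\alpha$ is.

**Assumption 2 (Kernel and Bandwidth).** *The kernel is $K(t)=(1-|t|^2)_+^q$ for an integer $q\ge1$. The order satisfies $p\ge m$, and $n^{\kappa-1/d}\le h\le n^{-\kappa}$ for some $\kappa>0$.*

This family contains the Epanechnikov, biweight and triweight kernels.

Constants $c,C>0$ depend only on $(d,\alpha,\gamma,M,p,q,\kappa)$ and the wavelet basis. Unless stated otherwise, $P$, $T$, the point $x\in\mathcal X$ and the unit vector $a$ may change with $n$, so the results are uniform in them. Put $\lambda_n=\log n$ if $d=2$ and $\lambda_n=1$ if $d\ge3$. Define

$$\xi_l(x)=\sum_{i=1}^nw_i\big\{\hat g_i(Y_l)-\hat g_i(\tilde T(X_l))\big\},\qquad n<l\le2n,$$

$$\mathcal B_n(x)=\sum_{i=1}^nw_iT(X_i)-T(x),\qquad \mathcal V_n(x)=h^{d-2}\,\mathbb V[\xi_l(x)\mid\mathcal D].$$

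**Theorem 1 (Distributional Approximation).** *Let Assumptions 1 and 2 hold, and let $nh^{2\alpha+d-2}=O(1)$. Then*

$$\frac{a'\{\hat T(x)-T(x)-\mathcal B_n(x)\}}{\sqrt{a'\mathcal V_n(x)a/(nh^{d-2})}}\rightsquigarrow\mathcal N(0,1).$$

*With probability tending to one, $|\mathcal B_n(x)|\le Ch^\alpha$ and $cI\preceq\mathcal V_n(x)\preceq C\lambda_nI$. If $d\ge3$, and $P$, $T$ and $x\in\Omega$ are fixed, then*

$$\mathcal V_n(x)\to_{\mathbb P}\frac{2}{(2\pi)^df(x)}\int_{\mathbb R^d}\frac{\omega\omega'\,\big|\int e^{-\mathrm i\omega't}k(t)\,dt\big|^2}{\{\omega'DT(x)^{-1}\omega\}^2}\,d\omega,$$

*where $k=\mathbf e_0'(\int\mathbf r_p\mathbf r_p'K)^{-1}\mathbf r_pK$ is the equivalent kernel.*

The bias $\mathcal B_n(x)$ is the error of a local polynomial fit to noiseless values of $T$. The unknown supports and the roughness of $f$ add no further first-order bias.

Let $\hat{\mathcal V}(x)$ be $h^{d-2}$ times the sample covariance matrix of $\xi_{n+1}(x),\dots,\xi_{2n}(x)$.

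**Theorem 2 (Variance Estimation).** *Under Assumptions 1 and 2, $a'\hat{\mathcal V}(x)a\,/\,a'\mathcal V_n(x)a\to_{\mathbb P}1$.*

Hence, if $nh^{2\alpha+d-2}\to0$, the usual Wald interval for $a'T(x)$ has asymptotically exact coverage. The same formula serves interior and boundary points.

For the risk bounds, let $\check T(x)$ be the projection of $\hat T([x])$ onto the closed ball of radius $M+M^2$ around the origin, where $[x]=\lfloor nx\rfloor/n$ coordinatewise. This ball contains $T(\mathcal X)$.

**Theorem 3 (Minimax Rates).** *Let $M$ be large enough that the uniform law on the unit ball satisfies Assumption 1. Taking infima over all estimators and suprema over all $(P,T)$ satisfying Assumption 1,*

$$\inf_{\bar T}\sup_{P,T}\ \sup_{x\in\mathcal X}\big(\mathbb E|\bar T(x)-T(x)|^2\big)^{1/2}\asymp\sqrt{\lambda_n}\;n^{-\frac{\alpha}{2\alpha+d-2}},$$

$$\inf_{\bar T}\sup_{P,T}\ \mathbb E\sup_{x\in\mathcal X}|\bar T(x)-T(x)|\asymp\sqrt{\lambda_n}\,\Big(\frac{\log n}{n}\Big)^{\frac{\alpha}{2\alpha+d-2}}.$$

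*The estimator $\check T$ attains the first rate with $h=n^{-1/(2\alpha+d-2)}$ and the second with $h=(\log n/n)^{1/(2\alpha+d-2)}$. The lower bounds hold even when $P$ and the support of $Q$ are known.*

In the plane the two rates are $\sqrt{\log n/n}$ and $\log n/\sqrt n$, for every $\alpha>1$. For $d\ge3$, integrating the pointwise bound gives the rate of Hütter and Rigollet (2021) without a logarithmic factor. Their model is larger than ours, since it allows Lipschitz domains and discontinuous densities.

## 4 Application to Confidence Bands

Many questions about a transport map concern all points at once. Examples are where mass is displaced, and whether a multivariate quantile function is affine. A confidence band answers such questions, but here the set it must cover is unknown.

Let $\mathcal G$ be the set of points of $n^{-1}\mathbb Z^d$ within distance $b$ of $\{X_1,\dots,X_n\}$, and let $\hat{\mathcal X}=\{x:[x]\in\mathcal G\}$. Write $\hat\sigma_s(x)^2=\hat{\mathcal V}_{ss}(x)/(nh^{d-2})$ for $s\le d$. Fix $\tau\in(0,1)$. Draw independent standard normal multipliers $Z_l$, and let $\hat q$ be the $(1-\tau)$-quantile, given the data, of

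$$\max_{x\in\mathcal G}\ \max_{s\le d}\ \frac{\big|\sum_lZ_l\{\xi_{ls}(x)-\bar\xi_s(x)\}\big|}{\big[\sum_l\{\xi_{ls}(x)-\bar\xi_s(x)\}^2\big]^{1/2}},$$

where $\bar\xi$ is the average of the $\xi_l$.

**Theorem 4 (Confidence Band).** *Let Assumptions 1 and 2 hold, and let $nh^{2\alpha+d-2}\log n\to0$. Then $\mathbb P[\mathcal X\subset\hat{\mathcal X}]\to1$, and*

$$\mathbb P\Big[\,|\hat T_s([x])-T_s(x)|\le\hat q\,\hat\sigma_s([x])\ \text{ for all }x\in\hat{\mathcal X},\ s\le d\,\Big]\to1-\tau .$$

*The maximal width of the band is $O_{\mathbb P}\big(\sqrt{\lambda_n\log n/(nh^{d-2})}\big)$.*

With a suitable bandwidth, the width is within a power of $\log n$ of the uniform minimax rate. For $d=2$ it attains that rate. Rejecting a family of maps when none of its members lies in the band gives a specification test of asymptotic level at most $\tau$.

## 5 Conclusion

We obtained pointwise and uniform inference for smooth optimal transport maps on unknown Euclidean domains, together with the exact minimax rates. The method applies local polynomial smoothing to a nearly unbiased estimate of the map at the observations.

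Three limitations remain. Assumption 1 excludes domains with corners. The procedure splits the sample and uses $(\alpha,\gamma,M)$. Finally, the pilot solves a nonconvex problem, and we make no claim about its computational cost.

---

# Supplemental Appendix

## SA-1 Setup

Assumptions 1 and 2 are in force, and $n$ is large. Put $\epsilon_n=n^{-\alpha/(2\alpha+d-2)}$. We use three facts about the scales:

- $\epsilon_n\le n^{-1/d}$, because $(\alpha-1)(d-2)\ge0$;
- $b^\alpha/\epsilon_n$ and $b/h$ tend to zero polynomially in $n$;
- $\delta/b$ and $\epsilon_n/b$ tend to zero faster than any power of $1/\log n$.

Each $S\in\mathcal T$ is a bi-Lipschitz bijection of $\mathbb R^d$. By interpolation, its derivatives of orders $1$ to $m$ are bounded by $C$, and $DS$ has $\gamma$-Hölder constant at most $C$. Suppose $S,S'\in\mathcal T$, $\|g\|_{S(z),\beta}\le L$ and $e=\sup_{\mathcal X}|S'-S|\le\beta/2$. Taylor's formula and $\int(\beta+|y-z|)^{-d-\gamma}dy\le C\beta^{-\gamma}$ give

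$$\big|P[g(S')-g(S)-Dg(S)(S'-S)]\big|\le CLe(e/\beta)^\gamma. \tag{2}$$

### SA-1.1 Some Analytic Facts

The domains in Assumption 1 are bounded, connected and uniformly Lipschitz. They therefore have the following standard properties, with uniform constants.

- Each $z\in\mathcal X$ is the apex of an open cone in $\Omega$ of fixed aperture and height. In particular, $\Omega\cap B(z,r)$ contains a ball of radius $cr$ for $r\le1$.
- Any $y,y'\in\Omega$ are joined by a path in $\Omega$ of length at most $C|y-y'|$.
- The Poincaré inequality holds on $\Omega$ (Boulkhemair and Chakib, 2007).

We also use the local Schauder estimate for the conormal problem (Gilbarg and Trudinger, 2001, Theorem 8.32, in the interior; Lieberman, 2013, Chapter 5, at the boundary). Write $\Omega_r(y)=\Omega\cap B(y,r)$. Let $\mathbf B$ be a symmetric, uniformly elliptic, $\gamma$-Hölder matrix field. Suppose $u\in H^1(\Omega)$ satisfies $\int_\Omega\mathbf B\nabla u\cdot\nabla v=\int_\Omega E\cdot\nabla v$ for all $v\in C_c^\infty(B(y,2r))$, where $y\in\mathcal X$ and $r\le r_0$. Then

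$$\sup_{\Omega_r(y)}|\nabla u|+r^\gamma[\nabla u]_{\gamma;\Omega_r(y)}\le C\Big\{r^{-d/2}\|\nabla u\|_{L^2(\Omega_{2r}(y))}+\sup_{\Omega_{2r}(y)}|E|+r^\gamma[E]_{\gamma;\Omega_{2r}(y)}\Big\}. \tag{3}$$

Here $[\cdot]_{\gamma;U}$ is the Hölder constant on $U$. The constants $r_0$ and $C$ depend only on $(d,\gamma,M)$ and the bounds on $\mathbf B$.

### SA-1.2 A High-Probability Event

Let $\mathcal E$ be the $\mathcal D$-measurable event on which (4) and (5) below hold. First, for every dyadic cube $I$ of side $r\in[\delta,1]$ and every polynomial $\pi$ of degree less than $d$,

$$|(P_n-P)[\pi\mathbb 1_I]|\le Cr^d(\delta/r)^{d/2}\sup_I|\pi|. \tag{4}$$

Second, for all $k$ and $2^{-j}\ge\delta$,

$$|(P_n-P)[\psi_{jk}(T)]|+|(Q_n-Q)[\psi_{jk}]|\le C\delta^{d/2}. \tag{5}$$

Both laws have bounded densities, and only $O(n)$ cubes and wavelets meet their supports. Bernstein's inequality, applied to a monomial basis in (4), gives $\mathbb P[\mathcal E^c]\le n^{-2}$ for large $C$.

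On $\mathcal E$, these cubes satisfy $P_n(I)\le Cr^d$. Hence, for every bounded $\zeta$,

$$|(P_n-P)[\zeta\mathbb 1_I]|\le Cr^d\big\{(\delta/r)^{d/2}\sup_I|\zeta|+\operatorname{osc}_I\zeta\big\}. \tag{6}$$

## SA-2 Preliminary Lemmas

The first lemma solves the population version of constraint (1).

**Lemma 1.** *Let $S\in\mathcal T$, $z\in\mathcal X$ and $0<\beta\le c$. There is a function $g$, supported in $B(0,C)$, with $\|g\|_{S(z),\beta}\le C$ and*

$$\big|\nabla v(z)-P[Dg(S)\nabla v]\big|\le C\beta^\alpha[\nabla v]_\alpha\quad\text{for all }v .$$

The second passes between $P$ and $P_n$. Its bounds hold simultaneously for all the functions named, so these functions may depend on $\mathcal D$. For a vector field $V$, put $N(V)=\max_{l\le n}|V(X_l)|+b^\alpha[V]_\alpha$.

**Lemma 2.** *On $\mathcal E$ the following hold.*

*(a) For $S\in\mathcal T$ and $2^{-j}\ge\delta$, $\ |(P_n-P)[\psi_{jk}(S)]|\le C\{\delta^{d/2}+2^{-j(d/2-1)}\delta^\alpha\log n\}$.*

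*(b) Every point of $\mathcal X$ is within $b/2$ of some $X_l$, $l\le n$. Moreover, $|V|+b|DV|\le CN(V)$ within distance $b$ of $\mathcal X$.*

*(c) For $S\in\mathcal T$ and $z\in\mathcal X$, $\ |(P_n-P)[Dg(S)V]|\le C(\delta/b)^{\gamma/2}(\log n)\,\|g\|_{S(z),b}\,N(V)$.*

*(d) If $\zeta$ is 1-Lipschitz and supported in the closed unit ball, then $|(P_n-P)[\zeta((\cdot-x)/h)]|\le Ch^d(\delta/h)^{1/2}$ for all $x$.*

The next two lemmas show that the pilot is uniformly accurate up to logarithms, and that the correction leaves a bias of smaller order than $\epsilon_n$.

**Lemma 3.** *On $\mathcal E$, $\ \sup_{\mathcal X}|\tilde T-T|\le C\epsilon_n(\log n)^3$.*

**Lemma 4.** *On $\mathcal E$, for every $i\le n$, constraint (1) is feasible and $\|\hat g_i\|_{\tilde T(X_i),b}\le C$. Moreover, for all $v$,*

$$\big|\nabla v(X_i)-P[D\hat g_i(\tilde T)\nabla v]\big|\le2\eta\sup_{\mathcal X}|\nabla v|+2\eta^{-1}b^\alpha[\nabla v]_\alpha, \tag{7}$$

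*and $\big|\mathbb E[\hat F(X_i)\mid\mathcal D]-T(X_i)\big|\le C\epsilon_n/\log n$.*

The last lemma describes the effect of smoothing.

**Lemma 5.** *On $\mathcal E$, uniformly over $x$ within distance $b$ of $\mathcal X$,*

$$\hat T(x)-T(x)=\mathcal B_n(x)+\frac1n\sum_{l=n+1}^{2n}\big\{\xi_l(x)-\mathbb E[\xi_l(x)\mid\mathcal D]\big\}+O(\epsilon_n/\log n). \tag{8}$$

*Moreover, $|\mathcal B_n(x)|\le Ch^\alpha$, $\ |\xi_l(x)|\le Ch^{1-d}$ and $cI\preceq\mathcal V_n(x)\preceq C\lambda_nI$.*

## SA-3 Proofs

### SA-3.1 Proof of Lemma 1

Choose a ball of radius $c\beta$ in $\Omega_\beta(z)$. Multiplying a smooth bump on this ball by a suitable polynomial gives a function $\varphi$ with $\int\varphi\pi=\pi(z)$ for all polynomials $\pi$ of degree at most $m$. It satisfies $|\varphi|+\beta|\nabla\varphi|\le C\beta^{-d}$. By Taylor's formula,

$$\Big|\nabla v(z)-\int\varphi\nabla v\Big|\le C\beta^\alpha[\nabla v]_\alpha. \tag{9}$$

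Put $\mathbf B=f\,(DS)^{-1}$ and fix a coordinate $s$. By the Lax–Milgram theorem there is $u\in H^1(\Omega)$, unique up to a constant, with

$$\int_\Omega\mathbf B\nabla u\cdot\nabla v=\int_\Omega\varphi\,\partial_sv\quad\text{for all }v\in H^1(\Omega). \tag{10}$$

Taking $v=u$ gives $\|\nabla u\|_2\le C\beta^{-d/2}$. We now prove decay in $\rho(y)=\beta+|y-z|$, by a duality argument familiar from the theory of Green's functions (see Grüter and Widman, 1982).

*Gradient bounds.* Fix $c_1\le1/5$ with $2Mc_1\le r_0$. If $|y-z|\le\beta/c_1$, apply (3) with $r=\beta$.

Otherwise put $r=c_1|y-z|\ge\beta$. For a square integrable field $E$ supported in $\Omega_{2r}(y)$, let $u_E$ solve $\int\mathbf B\nabla u_E\cdot\nabla v=\int E\cdot\nabla v$ for all $v$. Then $\|\nabla u_E\|_2\le C\|E\|_2$. Since $E$ vanishes on $B(z,2r)$, estimate (3) at $z$ gives

$$\Big|\int E\cdot\nabla u\Big|=\Big|\int\varphi\,\partial_su_E\Big|\le Cr^{-d/2}\|E\|_2 .$$

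Thus $\|\nabla u\|_{L^2(\Omega_{2r}(y))}\le Cr^{-d/2}$. Now apply (3) at $y$, where $\varphi$ vanishes.

In both cases, for $y,y'\in\mathcal X$ with $|y'-y|\le\rho(y)/2$,

$$|\nabla u(y)|\le C\rho(y)^{-d},\qquad |\nabla u(y')-\nabla u(y)|\le C|y'-y|^\gamma\rho(y)^{-d-\gamma}. \tag{11}$$

When $|y'-y|\ge r$, the second bound follows from the first.

*Bound on $u$.* Let $U=\Omega\setminus B(z,c_2)$ for a small constant $c_2$, and take $\beta\le c_2/2$. Normalize $u$ by $\int_Uu=0$. Let $u^*$ solve $\int\mathbf B\nabla u^*\cdot\nabla v=\int_Uuv$ for all $v$. The Poincaré inequality gives $\|\nabla u^*\|_2\le C\|u\|_{L^2(U)}$. By (10), and (3) at $z$,

$$\|u\|_{L^2(U)}^2=\int\varphi\,\partial_su^*\le C\|u\|_{L^2(U)}.$$

Together with (11) and the cone property, this yields $|u|\le C$ on $\Omega\setminus B(z,2c_2)$.

For any other $y$, the cone at $y$ contains a direction $\nu$ whose angle with $z-y$ is bounded below, because $d\ge2$. Along this direction, $|y+t\nu-z|\ge c(|y-z|+t)$. If $c_2$ is small, the segment ends outside $B(z,2c_2)$. Integrating (11) along it gives $|u(y)|\le C\rho(y)^{1-d}$.

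*Extension.* Split $u$ by a smooth partition of unity subordinate to the shells $\{\rho\asymp2^j\beta\}$ that meet $\mathcal X$. After rescaling space by $2^j\beta$, the $j$th piece has $C^{1,\gamma}$ norm at most $C(2^j\beta)^{1-d}$. By the path property, which is scale invariant, it satisfies the hypotheses of Whitney's extension theorem (Stein, 1970, Chapter VI). It therefore extends to $\mathbb R^d$ with comparable norm.

Cut off each extension outside a slightly larger shell and add the pieces. This gives an extension $\bar u$ of $u$, supported in $B(0,C)$, with $\|\bar u\|_{z,\beta}\le C$.

Let the $s$th coordinate of $g$ be $g_s=\bar u\circ S^{-1}$. Then $\|g\|_{S(z),\beta}\le C$, and $f\,\nabla g_s(S)=\mathbf B\nabla u$ on $\Omega$. The claim follows from (9) and (10). ∎

### SA-3.2 Proof of Lemma 2

(a) Put $r=2^{-j}$ and $\zeta=r^{d/2}\psi_{jk}(S)$. This function is bounded by $C$ and supported in a bounded number of dyadic cubes of side $r$.

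On a dyadic subcube of side $t\in[\delta,r]$, replace $S$ by its Taylor polynomial of degree $m$. This changes $\zeta$ by at most $Ct^\alpha/r$, and the new function has derivatives of order $d$ bounded by $Cr^{-d}$. Hence there is a piecewise polynomial $\zeta_t$ of degree less than $d$ with

$$|\zeta-\zeta_t|\le C\{t^\alpha/r+(t/r)^d\}.$$

Write $\zeta=\zeta_r+\sum_{\delta\le t<r}(\zeta_t-\zeta_{2t})+(\zeta-\zeta_\delta)$. Apply (4) to the piecewise polynomials, and use $P_n(I)\le C|I|$ for the last term. This gives

$$|(P_n-P)[\zeta]|\le Cr^d\sum_{\delta\le t\le r}\{t^\alpha/r+(t/r)^d\}(\delta/t)^{d/2}.$$

The terms $(t/r)^d$ contribute at most $C(\delta/r)^{d/2}$ to the sum. The terms $t^\alpha/r$ contribute at most the same if $\alpha>d/2$, and at most $Cr^{-1}\delta^\alpha\log n$ otherwise. Multiply by $r^{-d/2}$.

(b) Use dyadic cubes of side $r\asymp\sqrt{\delta b}$. By (4), each such cube inside $\Omega$ contains an observation. For $z\in\mathcal X$, the set $\Omega_{b/2}(z)$ contains a ball $B'$ of radius $cb$, and the observations are $Cr$-dense in $B'$. This proves the first claim.

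Let $\pi$ be the Taylor polynomial of $V$ at $z$ of degree $m$. On $B(z,b)$ we have $|V-\pi|+b|DV-D\pi|\le Cb^\alpha[V]_\alpha$. By equivalence of norms on polynomials,

$$\sup_{B(z,b)}(|\pi|+b|D\pi|)\le C\sup_{B'}|\pi|\le CN(V)+Cr\sup_{B(z,b)}|D\pi| .$$

Since $r/b\to0$, the last term is absorbed on the left.

(c) Use the same cubes. On a cube that meets $\Omega$ and contains $y$, part (b) bounds $|Dg(S)V|$ by $C\|g\|_{S(z),b}N(V)(b+|y-z|)^{-d}$. The oscillation is at most $C(r/b)^\gamma$ times this bound. Sum (6) over the cubes, using $\int_{B(0,C)}(b+|y-z|)^{-d}dy\le C\log n$.

(d) Sum (6) over cubes of side $r\asymp\sqrt{\delta h}$. ∎

### SA-3.3 Proof of Lemma 3

By (5), the pilot criterion at $T$ is at most $C\delta^{d/2}$, and hence so is its value at $\tilde T$. Combining this with (5) and Lemma 2(a),

$$\big|P[\psi_{jk}(\tilde T)-\psi_{jk}(T)]\big|\le C\{\delta^{d/2}+2^{-j(d/2-1)}\delta^\alpha\log n\}.$$

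For dyadic $r\in[\delta,1]$, let $g_r$ be the projection of $g$ onto the levels $2^{-j}\ge r$. Since $\sum_k|\langle g,\psi_{jk}\rangle|\le C2^{j(d/2-1)}\|g\|_{W^{1,1}}$, summing over the levels gives

$$\big|P[g_r(\tilde T)-g_r(T)]\big|\le C\|g\|_{W^{1,1}}(\log n)^2\{n^{-1/2}r^{1-d/2}+\delta^\alpha\}. \tag{12}$$

Put $e=\sup_{\mathcal X}|\tilde T-T|$.

*Consistency.* Write $T=\nabla\phi$ and $\tilde T=\nabla\tilde\phi$, and let $g=\tilde\phi^*-\phi^*$ be the difference of the convex conjugates. Both conjugates are $M^{-1}$-strongly convex, and $\nabla\phi^*(T(y))=\nabla\tilde\phi^*(\tilde T(y))=y$. Adding the two strong convexity inequalities gives

$$g(T)-g(\tilde T)\ge M^{-1}|\tilde T-T|^2 .$$

Subtract $g(0)$ from $g$, and cut it off outside a fixed ball containing $T(\mathcal X)\cup\tilde T(\mathcal X)$. The result is $C$-Lipschitz, so $|g-g_r|\le Cr$. Taking $r\asymp1/\log n$ in (12) gives $P[|\tilde T-T|^2]\le C/\log n$.

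The Lipschitz bounds and the cone property give $e^{d+2}\le CP[|\tilde T-T|^2]$. Thus $e\to0$, uniformly on $\mathcal E$.

*Rate.* We may assume $e\ge\epsilon_n$. Let $z\in\mathcal X$ attain $e$. For a small constant $\theta$, put $\beta=(\theta e)^{1/\alpha}$ and choose a dyadic $r\in(\theta\beta/2,\theta\beta]$. Then $r\ge\delta$, and $e/\beta\to0$ because $\alpha>1$.

Take $g$ from Lemma 1 with $S=T$, and take $\nabla v=\tilde T-T$. By (2),

$$e\le C\theta e+Ce(e/\beta)^\gamma+\big|P[g(\tilde T)-g(T)]\big| .$$

The wavelet projection is local and reproduces affine functions. Therefore

$$|D(g-g_r)(y)|\le Cr^\gamma(\beta+|y-T(z)|)^{-d-\gamma},$$

so replacing $g$ by $g_r$ in the bound for $e$ costs at most $C\theta^\gamma e$. Fix $\theta$ so small that the terms proportional to $e$ sum to at most $e/2$. Since $\|g\|_{W^{1,1}}\le C\log n$, inequality (12) yields

$$e\le C(\log n)^3\big\{n^{-1/2}e^{(1-d/2)/\alpha}+\delta^\alpha\big\}\le C(\log n)^3\epsilon_n .$$

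The last step uses $e\ge\epsilon_n$ and $n^{-1/2}\epsilon_n^{(1-d/2)/\alpha}=\epsilon_n$. ∎

### SA-3.4 Proof of Lemma 4

Apply Lemma 1 with $S=\tilde T$, $z=X_i$ and $\beta=b$. Since $(\delta/b)^{\gamma/2}\log n=o(\eta)$, Lemma 2(c) shows that the resulting $g$ satisfies (1). The minimizer therefore has norm at most $C$. Applying Lemma 2(c) to $\hat g_i$ turns (1) into (7).

Since $Y_l$ has the law of $T(X_l)$,

$$\mathbb E[\hat F(X_i)\mid\mathcal D]=\tilde T(X_i)+P[\hat g_i(T)-\hat g_i(\tilde T)].$$

Use (2), and then (7) with $\nabla v=T-\tilde T$. With $e=\sup_{\mathcal X}|\tilde T-T|$, the right side differs from $T(X_i)$ by at most

$$C\{e(e/b)^\gamma+\eta e+\eta^{-1}b^\alpha\}.$$

By Lemma 3, this is at most $C\epsilon_n/\log n$. ∎

### SA-3.5 Proof of Lemma 5

Let $x'$ be a point of $\mathcal X$ nearest to $x$. By Lemma 2(d),

$$\hat{\mathbf A}=f(x')\int_{(\Omega-x)/h}\mathbf r_p\mathbf r_p'K+o(1). \tag{13}$$

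The set $(\Omega-x)/h$ contains a ball $B'\subset B(0,1/2)$ of fixed radius. Hence the eigenvalues of $\hat{\mathbf A}$ lie in $[c,C]$. It follows that $|w_i|\le C(nh^d)^{-1}\mathbb 1\{|t_i|\le1\}$ and $\sum_i|w_i|\le C$.

The weights reproduce polynomials of degree $m$, so $|\mathcal B_n(x)|\le Ch^\alpha$. Lemma 4 now gives (8).

*Upper bounds.* Let $G=\sum_iw_i\hat g_i$. Because $P_n(I)\le C|I|$ for cubes of side $\delta$, for $\ell\in\{d-1,d\}$ we have

$$\sum_i|w_i|(b+|y-X_i|)^{-\ell}\le Ch^{-d}\int_{B(x,2h)}(b+|y-z|)^{-\ell}dz .$$

The norm bound of Lemma 4 then gives, for all $y$,

$$|G(\tilde T(y))|\le C(h+|y-x|)^{1-d},\qquad |DG(\tilde T(y))|\le C(\log n)(h+|y-x|)^{-d}. \tag{14}$$

For $y\in\mathcal X$ we have $|T(y)-\tilde T(y)|\le b/2$, so the same bounds hold on the whole segment from $\tilde T(y)$ to $T(y)$. Thus $|\xi_l|\le Ch^{1-d}$. Integrating the square of the first bound gives $\mathcal V_n\preceq C\lambda_nI$.

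*Lower bound.* For a unit vector $a$, put $H_n(t)=h^{d-1}a'G(\tilde T(x+ht))$. By (14),

$$|H_n(t)|\le C(1+|t|)^{1-d},\qquad|\nabla H_n|\le C\log n .$$

Let $\zeta$ be smooth, with compact support in $B(0,R)\cap(\Omega-x)/h$. Apply (7) to $v=h\zeta((\cdot-x)/h)$ and sum with the weights $w_i$. Since $\eta+\eta^{-1}(b/h)^\alpha\to0$,

$$\int f(x+ht)\,\nabla H_n(t)\cdot D\tilde T(x+ht)^{-1}\nabla\zeta(t)\,dt=\sum_iw_i\,\partial_a\zeta(t_i)+o(1).$$

On the left, freezing $f$ and $D\tilde T$ at $x'$ costs $O(h^\gamma\log n)$. By Lemma 2(d), the right side is $f(x')\int\hat k\,\partial_a\zeta+o(1)$. Integrating by parts on both sides,

$$\int H_n\operatorname{div}\big(D\tilde T(x')^{-1}\nabla\zeta\big)=\int\zeta\,\partial_a\hat k+o(1). \tag{15}$$

The error is uniform when $R$ and the derivatives of $\zeta$ up to order $m+2$ are bounded.

Choose $\zeta=\chi\,\partial_a\hat k$, where $\chi\ge0$ is a translate of a fixed bump, supported in $B'$. On the unit ball, $\hat k=K\pi$ for a polynomial $\pi$ whose coefficient vector has norm in $[c,C]$.

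If $\partial_a(K\pi)$ vanished on an open subset of the unit ball, the polynomial $(1-|t|^2)^q\pi(t)$ would be constant in direction $a$. As it vanishes on the unit sphere, this would force $\pi=0$. By compactness in $(\pi,a,B')$, we conclude that $\int\chi(\partial_a\hat k)^2\ge c$.

Subtracting a constant from $H_n$ leaves the left side of (15) unchanged. The Cauchy–Schwarz inequality therefore gives $\inf_\mu\|H_n-\mu\|_{L^2(B')}\ge c$. Since $X_l$ and $Y_l$ are independent,

$$a'\mathcal V_n(x)a\ge h^{d-2}\,\mathbb V[a'G(\tilde T(X_l))\mid\mathcal D]\ge M^{-1}\inf_\mu\|H_n-\mu\|^2_{L^2(B')}\ge c.\qquad∎$$

### SA-3.6 Proof of Theorem 1

Condition on any sequence of realizations of $\mathcal D$ in $\mathcal E$. The variables $a'\xi_l(x)$ are then i.i.d. By Lemma 5, their standardized versions are bounded by $Ch^{-d/2}=o(\sqrt n)$, so Lindeberg's theorem applies.

The bandwidth condition gives $\epsilon_n=O((nh^{d-2})^{-1/2})$, so the remainder in (8) is negligible. This proves the Gaussian limit. The bounds on $\mathcal B_n$ and $\mathcal V_n$ are in Lemma 5.

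Now let $d\ge3$, and fix $P$, $T$ and $x\in\Omega$. By (13), $\hat k\to k/f(x)$. By Lemmas 2(b) and 3, $D\tilde T(x)\to DT(x)$.

The function $H_n$ is a combination, with weights $w_i$, of functions bounded by $C|t-t_i|^{1-d}$ whose gradients are bounded by $C|t-t_i|^{-d}$. A small translation $s$ therefore changes $H_n$ by $O(|s|\log(1/|s|))$ in $L^1$ of any fixed ball. The envelope $C(1+|t|)^{1-d}$ is bounded and square integrable. By the Kolmogorov–Riesz theorem, $\{H_n\}$ is relatively compact in $L^2(\mathbb R^d)$.

By (15), every limit point $H$ solves

$$\operatorname{div}(DT(x)^{-1}\nabla H)=\partial_ak/f(x)$$

in distributions. This determines the Fourier transform of $H$, so $H_n\to H$ in $L^2$.

The mean of $G(\tilde T(X_l))$ is bounded, by (14). Hence

$$h^{d-2}\,\mathbb V[a'G(\tilde T(X_l))\mid\mathcal D]\to f(x)\|H\|_2^2 .$$

The term $G(Y_l)$ has the same limit, because (14) on segments gives

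$$\|G(T)-G(\tilde T)\|_{L^2(P)}\le Cb(\log n)h^{-d/2}=o(h^{1-d/2}).$$

Plancherel's identity turns $2f(x)\|H\|_2^2$ into the stated formula. ∎

### SA-3.7 Proof of Theorem 2

Given $\mathcal D$ in $\mathcal E$, let $W_l$ be the standardized version of $a'\xi_l(x)$. Since $|W_l|\le Ch^{-d/2}$ and $\mathbb E[W_l^2\mid\mathcal D]=1$, we have $\mathbb E[W_l^4\mid\mathcal D]\le Ch^{-d}$. By Chebyshev's inequality, the sample variance of the $W_l$ is $1+O_{\mathbb P}((nh^d)^{-1/2})$. ∎

### SA-3.8 Proof of Theorem 3

*Upper bounds.* Projection does not increase the error, and it bounds the loss on $\mathcal E^c$. Also $|T([x])-T(x)|\le C/n$. By Lemma 5,

$$\mathbb E|\check T(x)-T(x)|^2\le C\Big\{h^{2\alpha}+\frac{\lambda_n}{nh^{d-2}}+\epsilon_n^2\Big\}.$$

There are at most $Cn^d$ points $[x]$ with $x\in\mathcal X$. Bernstein's inequality for the average in (8) therefore gives

$$\mathbb E\sup_{\mathcal X}|\check T-T|\le C\Big\{h^\alpha+\sqrt{\frac{\lambda_n\log n}{nh^{d-2}}}+\frac{\log n}{nh^{d-1}}+\epsilon_n\Big\}.$$

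The third term is dominated by the second. The stated bandwidths give the two rates.

*Lower bounds.* Let $P$ be uniform on the unit ball. Let $T_v=\mathrm{id}+\nabla v$, where $v$ is smooth and compactly supported in the ball, with $|D^2v|\le1/2$ and $[\nabla v]_\alpha\le1$. Then $T_v\in\mathcal T$, and $T_v$ maps the ball onto itself.

Let $Q_v$ be the image of $P$, and put $\Delta_v=\det DT_v$. Since $P[\Delta_v]=1$,

$$\mathrm{KL}(Q_v\|P)\le\chi^2(Q_v\|P)=P[(\Delta_v-1)^2/\Delta_v]\le C\|D^2v\|_2^2. \tag{16}$$

Fix $\zeta\in C_c^\infty(B(0,1))$ that equals the first coordinate on $B(0,1/2)$. Let $\theta$ be a small constant. We use the two-point and Fano bounds of Tsybakov (2009, Theorems 2.2 and 2.5). They bound the risk below by a constant times the separation of the hypotheses, provided the divergences of the full samples are bounded (two hypotheses) or at most a small multiple of the logarithm of their number (many hypotheses).

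For $d\ge3$, take $v_z=\theta h^{\alpha+1}\zeta((\cdot-z)/h)$. Then $|\nabla v_z(z)|=\theta h^\alpha$. By (16), the divergence of the full sample is at most $C\theta^2nh^{2\alpha+d-2}$.

- Comparing $0$ with $v_0$, for $h=n^{-1/(2\alpha+d-2)}$, gives the pointwise bound.
- Using $ch^{-d}$ disjointly supported translates, for $h=(\log n/n)^{1/(2\alpha+d-2)}$, gives the uniform bound.

For $d=2$, let $J\asymp\log n$ be the largest integer with $2^{2J\alpha}\le\sqrt n$, and take

$$v_z=\theta n^{-1/2}\sum_{j=J+1}^{2J}2^{-j}\zeta(2^j(\cdot-z)).$$

Then $|D^2v_z|+[\nabla v_z]_\alpha\le C\theta$ and $|\nabla v_z(z)|=\theta J/\sqrt n$. The Hessians of the summands are supported in disjoint annuli, so $n\|D^2v_z\|_2^2\le C\theta^2J$.

- Comparing $0$ with $v_0/\sqrt J$ gives the pointwise bound $c\sqrt{J/n}$.
- Using $c2^{2J}$ disjointly supported translates gives the uniform bound $cJ/\sqrt n$. ∎

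### SA-3.9 Proof of Theorem 4

We use three results of Chernozhukov, Chetverikov and Kato. Let $W_1,\dots,W_n$ be i.i.d. centered vectors in $\mathbb R^N$, $N\ge3$, whose coordinates have unit variance and are bounded by $L$. Let $U$ be centered Gaussian with the same covariance. Let $U'$ be centered Gaussian with unit variances and covariance entrywise within $\Delta\le1$ of that of $U$.

- The Kolmogorov distance between $|n^{-1/2}\sum_lW_l|_\infty$ and $|U|_\infty$ is at most $C\{L^2\log^7(nN)/n\}^{1/6}$ (2017, Proposition 2.1).
- The Kolmogorov distance between $|U|_\infty$ and $|U'|_\infty$ is at most $C\Delta^{1/3}\log^{2/3}(N/\Delta)$ (2015, Theorem 2).
- For all $t$ and $s>0$, $\ \mathbb P[t<|U|_\infty\le t+s]\le Cs\sqrt{\log N}$ (2017, Lemma A.1).

Condition on $\mathcal D$ in $\mathcal E$. Lemma 2(b) gives $\mathcal X\subset\hat{\mathcal X}$. Let $W_l$ collect the standardized $\xi_{ls}(x)$ for $x\in\mathcal G$ and $s\le d$. Lemma 5 applies on $\mathcal G$, so $N\le Cn^d$ and $L\le Ch^{-d/2}$.

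By Bernstein's inequality, with probability tending to one, all sample covariances and correlations of the $W_l$ are within

$$\Delta=C\sqrt{\log n/(nh^d)}$$

of their population values. Both $\Delta$ and $L^2/n$ vanish polynomially.

The multiplier statistic is $|U'|_\infty$, where $U'$ has the sample correlation matrix. Hence, with probability tending to one, $\hat q$ lies between the quantiles of $|U|_\infty$ at levels $1-\tau-o(1)$ and $1-\tau+o(1)$.

By the bandwidth condition, $h^\alpha+\epsilon_n/\log n+1/n=o((nh^{d-2}\log n)^{-1/2})$. Thus (8) and the lower bound on $\mathcal V_n$ give

$$\sup_{x\in\hat{\mathcal X}}\ \max_{s\le d}\frac{|\hat T_s([x])-T_s(x)|}{\hat\sigma_s([x])}=\Big|n^{-1/2}\sum_lW_l\Big|_\infty+o_{\mathbb P}\big((\log n)^{-1/2}\big).$$

The first and third cited bounds show that the coverage probability tends to $1-\tau$. Finally, $\hat q\le C\sqrt{\log n}$, and the upper bound on $\mathcal V_n$ gives the stated width. ∎
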